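\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\hd}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\begin{document}

\title{\bf On the Conjecture of Woods for $n\le 15$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathbb L$ be a lattice of determinant $1$ in $\mathbb R^n$, reduced in the sense of Korkine and Zolotareff, whose first diagonal entry is the largest. Woods conjectured that its covering radius is at most $\sqrt n/2$. The conjecture is known to hold for $n\le10$ and to fail for $n\ge24$. We prove it for every $n\le15$, and show that only the cubic lattice attains the bound. The proof needs only a weaker hypothesis, which all stable lattices also satisfy. The dimensions $16\le n\le23$ remain open.
\end{abstract}

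\section{Introduction}
Consider real linear forms $L_1,\dots,L_n$ in $n$ variables, of determinant $1$, and real numbers $c_1,\dots,c_n$. Minkowski's conjecture says that $|(L_1+c_1)\cdots(L_n+c_n)|\le2^{-n}$ at some integer point. By the work of Birch and Swinnerton-Dyer [1] and McMullen [14], it holds in dimension $n$ if the following statement holds in all dimensions up to $n$.

\hd{Conjecture I.} \emph{A lattice of determinant $1$ whose shortest vectors span $\mathbb R^n$ has covering radius at most $\sqrt n/2$.}\medskip

Woods proposed a stronger statement. In suitable Cartesian coordinates a lattice $\mathbb L$ has a basis
$$(A_1,0,\dots,0),\ (a_{2,1},A_2,0,\dots,0),\ \dots,\ (a_{n,1},\dots,a_{n,n-1},A_n)$$
in which $A_i$ is the minimal length of the projection of $\mathbb L$ to the last $n-i+1$ coordinates. This is a reduced basis in the sense of Korkine and Zolotareff [13].

\hd{Conjecture II (Woods).} \emph{If $A_1\cdots A_n=1$ and $A_1=\max_iA_i$, then $\mathbb L$ has covering radius at most $\sqrt n/2$.}\medskip

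Woods [18] settled the dimensions $4\le n\le6$, Hans-Gill, Raka and Sehmi [8], [9] the dimensions $7$ and $8$, and Kathuria and Raka the dimensions $9$ (in [10], where this is Conjecture III) and $10$ (in [12]). For $n=11,\dots,15$ they obtained in [11] the radius $\sqrt{\omega_n}/2$ with $\omega_n=11.62$, $13$, $14.456$, $15.956$, $17.499$. Both conjectures were disproved for $n\ge30$ by Regev, Shapira and Weiss [16], and for $n\ge24$ by Chen and Xu [3]. We prove

\hd{Theorem 1.} \emph{Woods' conjecture holds for all $n\le15$. The radius $\sqrt n/2$ is needed only when $\mathbb L$ is isometric to $\mathbb Z^n$.}\medskip

Hence Conjecture I and Minkowski's inequality also hold for $n\le15$.

For a lattice $\Lambda$ let $d(\Lambda)$, $\lambda(\Lambda)$ and $\mu(\Lambda)$ be its determinant, minimal length and covering radius, and let $\Lambda^*$ be its dual. If $M$ is a primitive sublattice, possibly $0$, the \emph{quotient} $\Lambda/M$ is the projection of $\Lambda$ to $M^\perp$. Call $\Lambda$ a \emph{W-lattice} if $\lambda(\Lambda)\ge1$ and every quotient has determinant at most $1$. Every stable lattice (one of determinant $1$ with no sublattice of smaller determinant) is a W-lattice.

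\hd{Theorem 2.} \emph{A W-lattice $\Lambda$ of rank $m\le15$ satisfies
$$4\mu(\Lambda)^2\le m-15+15\,d(\Lambda)^{2/15},$$
with equality only if $\Lambda$ is isometric to $\mathbb Z^m$.}\medskip

By the AM-GM inequality the right side is at most $m\,d(\Lambda)^{2/m}$. Under Woods' hypothesis $A_1^{-1}\mathbb L$ has a flag with all heights at most $1$, and so does each of its quotients. Thus it is a W-lattice, and Theorem 1 follows.

The earlier proofs split a reduced basis of $\mathbb L$ into blocks and treat a large number of cases. We reduce the dual lattice instead. A theorem of Erdahl then gives a linear bound for blocks of length up to five, and averaging over the positions of the blocks leaves a single inequality. Perfect Delaunay polytopes, which underlie this bound, were linked with Minkowski's conjecture in another way by Shapira and Weiss [17]; see also [5].

We expect Woods' conjecture to be true exactly for $n\le23$, but we have not been able to prove it for $16\le n\le23$.

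\section{Preliminary Lemmas}
Put $C(\Lambda)=4\mu(\Lambda)^2$ and $D(\Lambda)=-2\log d(\Lambda)$. Lemma 1 is due to Woods [18]. Lemma 2 combines [13] with a result of Pendavingh and van Zwam [15]. Lemma 3 contains the classical values of Hermite's constants $\gamma_m$ (see [2]) and the bounds of Cohn and Elkies [4]: if $\delta_m$ is their bound for the centre density, $\Delta_m$ is $2\log(2^m\delta_m)$ rounded up.

\hd{Lemma 1.} \emph{$C(\Lambda)\le C(M)+C(\Lambda/M)$ for every primitive sublattice $M$.}

\hd{Lemma 2.} \emph{Let $\kappa_0=1$, $\kappa_1=\frac34$, $\kappa_2=\frac23$, $\kappa_3=\frac12$ and $\kappa_{k+4}=0.46873\,\kappa_k$. Every reduced basis satisfies $A_{i+k}^2\ge\kappa_kA_i^2$.}

\hd{Lemma 3.} \emph{For $m\le7$ we have $\gamma_m^m\le64$. For $8\le m\le15$, a periodic set in $\mathbb R^m$ with mutual distances at least $1$ has at most $e^{\Delta_m/2}$ points per unit volume, where}
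$$\begin{array}{c|cccccccc}
m&8&9&10&11&12&13&14&15\\\hline
\Delta_m&5.5455&6.817&8.170&9.600&11.100&12.666&14.294&15.979
\end{array}$$
\emph{For all $m\le15$ we have $\gamma_m<e^{1.07}$.}

\hd{Lemma 4.} \emph{If $\Lambda$ has rank $k\le5$, then $C(\Lambda)\le k/\lambda(\Lambda^*)^2$.}

\hd{Proof.} The polynomials of degree at most two that are nonnegative on $\Lambda$ form a closed pointed cone. By Erdahl [6, Theorem 2.1], its extreme rays are generated by the constant $1$, by certain squares of affine functions, and by the polynomials defining the empty ellipsoids of perfect Delaunay polytopes of quotients of $\Lambda$. The interval is the only perfect Delaunay polytope of dimension at most five [6]. (Both facts are also stated in [5].) So if $c$ is a point at distance $\mu=\mu(\Lambda)$ from $\Lambda$, then
$$|x-c|^2-\mu^2=q(x)+\sum_ic_i(\xi_i\cdot x-a_i)(\xi_i\cdot x-a_i-1),$$
where $q\ge0$ on $\mathbb R^k$, $c_i>0$, $a_i\in\mathbb Z$ and $0\ne\xi_i\in\Lambda^*$. Putting $x=c$ gives $4\mu^2\le\sum c_i$. The trace of the quadratic part gives $\sum c_i|\xi_i|^2\le k$.\eop

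\hd{Lemma 5.} \emph{If $\Lambda$ has rank two, $\lambda(\Lambda)^2=B_1$, $d(\Lambda)^2=B_1B_2$ and $B_2\le B_1$, then $C(\Lambda)\le2B_2-\frac23(B_1-B_2)$.}

\hd{Proof.} Take $B_1=1$ and a basis $(1,0)$, $(a,\sqrt{B_2})$ with $0\le a\le\frac12$. Then $1-B_2\le a^2\le a(1-a)\le\frac14$. The circumradius of the non-obtuse basic triangle gives
$$C(\Lambda)=1+\frac{(B_2-a(1-a))^2}{B_2}\le4B_2-3+\frac1{B_2}.$$
The right side is convex, and it agrees with the asserted bound at $B_2=\frac34$ and at $B_2=1$.\eop

The next lemma uses the function with which Cohn and Elkies [4] recover Levenshtein's packing bound. Bounding holes by means of the dual minimum is an idea found in the work of Yudin. Let $z_m$ be the first positive zero of the Bessel function $J_{m/2}$, and put
$$Z_m=\frac{z_m^2}{\pi^2},\qquad V_m=\frac{(z_m^2/4\pi)^{m/2}}{\Gamma(m/2+1)}.$$

\hd{Lemma 6.} \emph{Let $\Lambda$ have rank $m\ge2$, with $\lambda(\Lambda)\ge1$, $\lambda(\Lambda^*)^2\ge R\ge Z_m/4$ and $C(\Lambda)\ge T\ge4$. If $RT<4Z_m$, then
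$$D(\Lambda)+2\log(1+K)\le2\log V_m,\qquad\text{where}\quad K=\Big(\frac{Z_m-R}{Z_m-RT/4}\Big)^{(m+1)/2}.$$}

\hd{Proof.} We drop the subscript $m$. Let $\rho=z/2\pi$, so that $Z=4\rho^2$. Let $\chi_a$ be the indicator of the ball $|\xi|\le a$; then $\int\chi_\rho=V$. The function $H(r)=r^{1-m/2}J_{m/2-1}(2\pi r)$ decreases on $[0,\rho]$, with $H(\rho)<0=H'(\rho)$. Hence $\psi(\xi)=(1-H(|\xi|)/H(\rho))\chi_\rho(\xi)$ is nonnegative, radially decreasing and $C^1$, and $\psi+\nabla^2\psi/4\pi^2=\chi_\rho$. Put
$$f(x)=\widehat\psi(x)\widehat\chi_\rho(x)=(1-|x|^2)\widehat\psi(x)^2.$$
Then $f(0)=V^2$, $\widehat f=\psi*\chi_\rho\ge0$ and $\widehat f(0)=V$. Poisson summation applies, since $f=O(|x|^{-m-3})$ and $\widehat f$ vanishes for $|\xi|^2\ge Z$.

We claim that $\widehat f(\xi)/(Z-u)^{(m+1)/2}$ is a decreasing function of $u=|\xi|^2$ on $[\rho^2,Z)$. As $\psi$ is a mixture of the $\chi_a$ with $a\le\rho$, it suffices to prove this for $\chi_a*\chi_\rho$. This function vanishes for $u\ge(\rho+a)^2$. For smaller $u$ its derivative is a negative constant times $h^{m-1}/\sqrt u$, where $h$ is the radius of the intersection of the two boundary spheres:
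$$4h^2=\big((\rho+a)^2-u\big)\big(1-(\rho-a)^2/u\big).$$
The logarithmic derivative of $h^2/(Z-u)$ is
$$\frac{(\rho-a)^2}{u(u-(\rho-a)^2)}-\frac{(\rho-a)(3\rho+a)}{((\rho+a)^2-u)(Z-u)}.$$
It decreases in $u$, and it is nonpositive at $u=\rho^2$ because $3(\rho-a)(2\rho+a)\le(3\rho+a)(2\rho-a)$. So $\chi_a*\chi_\rho=\int_u^Z(Z-v)^{(m-1)/2}q(v)\,dv$ with $q$ decreasing, and the claim follows.

Put $\mu=\sqrt T/2$. The claim gives $\widehat f(\xi)\ge K\widehat f(\mu\xi)$ for $0\ne\xi\in\Lambda^*$. Choose $c$ at distance at least $\mu$ from $\Lambda$. Then $\sum_{v\in\Lambda}f(v)\le V^2$ and $\sum_{v\in\Lambda}f((v-c)/\mu)\le0$. By Poisson summation,
$$V+\sum_{\xi\ne0}\widehat f(\xi)\le d(\Lambda)V^2\qquad\text{and}\qquad V\le\sum_{\xi\ne0}\widehat f(\mu\xi).$$
Therefore $1+K\le d(\Lambda)V$.\eop

Finally we need some elementary estimates. For $0<r<1$ and real $s$ put
$$\tau=\log\frac1r,\qquad g=\frac{1-r}\tau,\qquad p=1-g+g\log g,\qquad w=2.639(1+r)\tau-3.351(1-r),$$
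$$F(r,s)=\max\{w,\,2(1-r)\}+gs,\qquad\phi_k(s)=k(1-e^{-s/k}).$$
The tangent line of slope $g$ gives, for $a,k>0$,
\begin{equation}\label{tan}
a(1-e^{-s/k})\le gs+a-kg-kg\log\frac a{kg};\qquad\text{in particular}\quad\phi_k(s)\le gs+kp.
\end{equation}

\hd{Lemma 7.} \emph{Let $\tau\le2.14$, so that $g>0.41$.
\begin{itemize}
\item[(i)] If $r\le\frac12$, then $F\ge0.53+\phi_{12}(s)$. If also $\tau\le1.94$, then $F\ge0.02+\phi_{15}(s)$.
\item[(ii)] If $r\le\frac34$, then $F\ge\min\{0.53+\phi_{12}(s),\ 0.467+0.87s\}$.
\item[(iii)] If $k\in\{6,7,8\}$ and $s\le k\tau$, then $F\ge(k+2)(1-e^{-s/k})-\varepsilon_k$, where $\varepsilon_6=\varepsilon_7=0$ and $\varepsilon_8=0.03$.
\item[(iv)] If $r\ge\frac12$, then $F>\eta(r)+\phi_{15}(s)$, where
$$\eta(r)=\tfrac7{15}\min\{\tfrac14,1-r\}+\tfrac25\min\{\tfrac13,1-r\}+\tfrac15(1-r).$$
\end{itemize}}

\hd{Proof.} (i) Differentiate with respect to $\tau$. We have $w''=r(2.639\tau-1.927)\le0.468$. From $g=\int_0^1e^{-\tau u}du$ we get $r/3\le g''\le g/3$, so $p''\ge g''\log g\ge-1/(3e)$. Hence $(w-12p)''\le1.94$ and $(w-15p)''\le2.31$. Rounding down, we have
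$$\begin{array}{c|cccccccccc}
\tau&\log2&0.8&1&1.2&1.4&1.6&1.8&1.9&1.94&2.14\\\hline
w-12p&.551&.559&.556&.545&.540&.549&.579&.603&.614&.686\\
w-15p&.422&.395&.322&.237&.154&.086&.039&.025&.021&
\end{array}$$
On an interval of length $l$, a function with second derivative at most $c$ is at least its smaller end value minus $cl^2/8$. So $w-12p>0.53$ and $w-15p>0.02$ in the stated ranges. Now use \eqref{tan}.

(ii) We may assume $\frac12\le r\le\frac34$, so that $0.721<g<0.87$. In this range $w+4g$ is convex in $\tau$. At $\tau=0.56$ it exceeds $3.9479$ and its derivative lies in $(-0.002,0)$. Hence
\begin{equation}\label{four}
F(r,s)\ge3.947+g(s-4).
\end{equation}
For $s\le4$ this is at least $0.467+0.87s$. For $s\ge4$ it exceeds the concave function $0.53+\phi_{12}(s)$, whose value and slope at $4$ are less than $3.932$ and $0.717$.

(iii) Put $r_6=r_7=0.62$ and $r_8=0.66$. If $r\ge r_k$, then $g\le(1+2/k)r$. So $F-(k+2)(1-e^{-s/k})$ decreases for $s\le k\tau$, and it is nonnegative at $s=k\tau$.

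If $\frac12\le r<r_k$ and $s\le4$, then \eqref{four} gives $F\ge0.767+0.795s$ for $k=6,7$ and $F\ge0.667+0.82s$ for $k=8$. For these slopes and $a=k+2$, the constant term in \eqref{tan} is less than $0.764$, $0.760$, $0.675$ respectively, which suffices.

In the remaining cases $F\ge0.53+\phi_{12}(s)$. The minimum over $s$ of $0.53+\phi_{12}(s)-(k+2)(1-e^{-s/k})$ is
$$10.53-k-(12-k)\Big(\frac k{k+2}\Big)^{k/(12-k)},$$
which equals $0.03$, $0.013\ldots$, $-0.03$ for $k=6,7,8$.

(iv) The function $p$ is convex in $r$, and $2(1-r)-\eta(r)$ is linear between the points $\frac12,\frac23,\frac34,1$. Its values there are $0.65$, $0.35$, $\frac7{30}$, $0$. Those of $15p$ are at most $0.646$, $0.253$, $0.135$, $0$. Use \eqref{tan} again.\eop

\section{Plan of the Proof}
Suppose that Theorem 2 fails, and let $\Lambda$ be a counterexample of least rank $m$. Write $C=C(\Lambda)$ and $D=D(\Lambda)\ge0$. Thus $\Lambda$ is not isometric to $\mathbb Z^m$, and
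\begin{equation}\label{T}
C\ge T:=m-\phi_{15}(D).
\end{equation}
In this section we derive an upper bound for $C$ with a free parameter $t$. In Sections 4 and 5 we choose $t$ so as to contradict \eqref{T}.

Every lattice $M$ has a canonical filtration whose successive quotients are multiples of stable lattices [7]. To a quotient of rank $l$ and determinant $d$ attach the \emph{slope} $d^{2/l}$, counted $l$ times. The slopes $\sigma_i$ increase along the filtration, and their product is $d(M)^2$. By Lemma 1 and the minimality of $m$,
\begin{equation}\label{slope}
C(M)\le\sum\sigma_i\qquad\text{if }\operatorname{rank}M<m.
\end{equation}

Take a reduced basis of $\Lambda^*$. Let $\Lambda_i$ be the sublattice of $\Lambda$ orthogonal to its first $m-i$ vectors, and put $B_i=d(\Lambda_i/\Lambda_{i-1})^2$. Then
$$\lambda(\Lambda_i^*)^2=1/B_i,\qquad B_{i+k}\ge\kappa_kB_i,\qquad B_1\ge1\ge B_m.$$
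The dual of $\Lambda_i/\Lambda_{i-k}$ is a sublattice of $\Lambda_i^*$. So Lemma 4 gives
\begin{equation}\label{block}
C(\Lambda_i/\Lambda_{i-k})\le kB_i\qquad(k\le5).
\end{equation}
For $k=2$ this corresponds to the ``weak inequality'' of [10].

Put $b=\min B_i$. Since $1/B_i\le\lambda(\Lambda_i)^2\lambda(\Lambda_i^*)^2\le\gamma_i^2$, we have $b>e^{-2.14}$.

We also have $b<1$. Otherwise all $B_i$ equal $1$, and $C\ge m$. Then $\Lambda/\Lambda_1$ is a W-lattice with $C(\Lambda/\Lambda_1)\ge m-1$, so it is cubic. A deepest hole of $\Lambda$ must project to the centre of a cube, and the lattice points above each vertex of this cube must have heights in $\frac12+\mathbb Z$ relative to the hole. This makes $\Lambda$ cubic.

Let $j$ be the last index with $B_j\le\max\{b,\frac12\}$. Let $x_1\ge\dots\ge x_j=b$ be the numbers $B_1,\dots,B_j$ in decreasing order, and put $x_i=b$ for $i>j$.

\hd{Lemma 8.} \emph{We have $x_1\ge1$ and $x_{i+k}\ge\kappa_kx_i$ for all $i,k$.}

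\hd{Proof.} We may assume $k\le4$ and $u:=\kappa_kx_i>b$. It suffices to find $k$ of the numbers $B_1,\dots,B_j$ in $[u,x_i)$. If $B_j<u$, take the $k$ terms following the last one that is at least $x_i$. Otherwise $u\le B_j\le\frac12$. Then the first term below $u$ has index at least $5$, and we take the $k$ terms preceding it.\eop

\hd{Lemma 9.} \emph{With $\beta=\frac2{15}\max\{0,1-x_2\}$,
$$C(\Lambda_j)\le\sum_{i=1}^jx_i-\sum_{i=1}^4\Big(1-\frac i5\Big)(x_i-b)-\beta.$$}

\hd{Proof.} Fix a residue class modulo $5$, and cut $1,\dots,j$ after every index in that class. Cut each piece again after every $i$ for which $B_i$ is at most all later terms of the piece. By Lemma 1 and \eqref{block}, $C(\Lambda_j)\le\sum_i\min\{B_i,\dots,B_{e(i)}\}$, where $e(i)$ is the end of the original piece containing $i$. For the class $2$ the first piece is $\{1,2\}$, and Lemma 5 saves a further $\frac23\max\{0,B_1-B_2\}\ge5\beta$. Averaging over the five classes gives $C(\Lambda_j)\le\sum_{i\le j}B_i-G-\beta$, where
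$$G=\frac15\sum_{i=1}^j\sum_{k=0}^4\big(B_i-\min\{B_i,\dots,B_{\min(i+k,j)}\}\big).$$
Write each difference as the length of the set of $u$ with $\min\{\cdots\}\le u<B_i$. For fixed $u\ge b$, consider the maximal runs of indices $i\le j$ with $B_i>u$, and let $N(u)$ be their total length. A run of length $l$ that ends before $j$ contributes
$$\nu(l)=\sum_{i=1}^{\min(l,4)}\Big(1-\frac i5\Big)$$
to the integrand. If $u\ge B_j$, all runs end before $j$. As $\nu$ is subadditive, they contribute at least $\nu(N(u))$. If $b\le u<B_j$, then $u<\frac12$. The first run then has length at least $4$ and ends before $j$, so it contributes $2\ge\nu(N(u))$. Thus $G\ge\int_b^\infty\nu(N(u))\,du=\sum_{i\le4}(1-\frac i5)(x_i-b)$.\eop

\hd{Lemma 10.} \emph{Let $t>b$ and $x_4\le t\le x_1$, and suppose that $t\ge1$ or $j=m$. Put $r=b/t$, let $g=g(r)$, and put
$$\theta_i=\begin{cases}(1-\frac i5)(t-x_i)&\text{if }x_i\le t,\\[1mm]
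\frac i5(x_i-t)-tg\log(x_i/t)&\text{if }x_i\ge t.\end{cases}$$
Then}
\begin{equation}\label{main}
C\le mt-tF(r,\,D+m\log t)+\theta_1+\theta_2+\theta_3+\theta_4-\beta.
\end{equation}

\hd{Proof.} Let $\ell(x)=t-x-tg\log(t/x)$. It vanishes at $b$ and $t$, and is nonnegative between them. Put $u_i=\min\{x_i,t\}$ for $i\ge1$ and $u_i=t$ for $i\le0$. By Lemma 8, $u_{i+k}\ge\kappa_ku_i$. If $h=\log(u_i/u_{i+2})$, then $h\le\log\frac32$, and so
$$\int_{u_{i+2}}^{u_i}\ell(x)\frac{dx}x-\frac h2\big(\ell(u_i)+\ell(u_{i+2})\big)=\Big(\frac h2\coth\frac h2-1\Big)(u_i-u_{i+2})\le0.0137(u_i-u_{i+2}).$$
Sum over all $i$. The interval $[b,t]$ is covered twice, and $\ell(u_i)$ has coefficient $\frac12\log(u_{i-2}/u_{i+2})\le\frac12\log(1/\kappa_4)$. Now $\int_b^t\ell(x)\,dx/x=t(\frac12(1+r)\tau-(1-r))$ and $4/\log(1/\kappa_4)>5.278$. Using also $\ell(u_i)\ge0$, we obtain
\begin{equation}\label{trap}
\sum_i\ell(u_i)+2(t-b)\ge t\max\{w,\,2(1-r)\}.
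\end{equation}

The slopes of $\Lambda/\Lambda_j$ are at most $1$, since $\Lambda$ is a W-lattice. They are at least $b$, since all $B_i\ge b$. Let $y_1,\dots,y_m$ consist of these slopes and $x_1,\dots,x_j$. Their product is $e^{-D}$, so
$$\sum y_i=mt-tg(D+m\log t)-\sum\ell(y_i),\qquad\sum\ell(y_i)\ge\sum\ell(u_i)+\sum_{x_i>t}\ell(x_i).$$
By Lemmas 1 and 9 and \eqref{slope},
$$C\le\sum y_i-2(t-b)-\sum_{i\le4}\Big(1-\frac i5\Big)(x_i-t)-\beta.$$
Together with \eqref{trap} this gives \eqref{main}.\eop

\hd{Remark.} We shall twice use the region $a_1\ge a_2\ge a_3\ge1$, $a_1\le2$, $a_2\le\frac32$, $a_3\le\frac43$. In logarithmic coordinates it is a polytope with vertices
$$(1,1,1),\ (2,1,1),\ (\tfrac32,\tfrac32,1),\ (2,\tfrac32,1),\ (\tfrac43,\tfrac43,\tfrac43),\ (2,\tfrac43,\tfrac43),\ (\tfrac32,\tfrac32,\tfrac43),\ (2,\tfrac32,\tfrac43).$$
Put $\sigma=\log(a_1a_2a_3)$ and $S_c=0.2(a_1-1)+0.4(a_2-1)+c(a_3-1)$. The following inequalities hold at the vertices, and hence by convexity throughout:
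\begin{equation}\label{vert}
S_{0.45}\le0.41\sigma,\qquad S_{0.6}\le0.47\sigma,\qquad S_{0.6}<0.441\sigma+0.02.
\end{equation}

\section{Easy Cases}
\hd{Proposition 1.} \emph{The case $x_4\ge1$ does not arise. Neither does the case $j=m=15$, $b<\frac12$.}

\hd{Proof.} Take $t=x_4$, which exceeds $b$. We first show that $\tau=\log(t/b)<1.94$. Let $q$ be the last index with $B_q=b$.

If $q=15$, Lemma 3 applied to $\sqrt b\,\Lambda^*$ gives $\sum_{i\le15}\log(x_i/b)\le15.979$. By Lemma 8 this sum is at least $14\tau+\log(\kappa_1\cdots\kappa_{10})>14\tau-11.044$. So $\tau<1.94$.

Let $q\le14$. If four of $B_1,\dots,B_q$ are at least $t$, then $b\ge\kappa_{10}t$. If not, then $B_i\ge t$ for some $q<i\le j$. In that case $B_j\le\frac12$, so $t\le1/(2\kappa_{14-q})$ and $b/t\ge2\kappa_{q-1}\kappa_{14-q}\ge\kappa_{10}$. In both cases $\tau\le\log(1/\kappa_{10})<1.94$.

Hence $g>0.441$. By Lemma 8 the numbers $a_i=x_i/t$ lie in the region of the Remark, and $\sum\theta_i=t(S_{0.6}-g\sigma)$. By \eqref{vert} this is less than $0.02t$, and it is at most $0$ if $r\ge\frac12$. So \eqref{main} and Lemma 7(i), (iv) give
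$$C<mt-t\phi_{15}(D+m\log t)=(m-15)t+15e^{-D/15}t^{1-m/15}.$$
The right side equals $T$ at $t=1$, is nonincreasing for $t\ge1$, and is constant if $m=15$. This contradicts \eqref{T}.\eop

From now on $x_4<1$. Thus $x_1\le2$, $x_2\le\frac32$ and $x_3\le\frac43$.

\hd{Proposition 2.} \emph{The case $b\ge\frac12$ does not arise.}

\hd{Proof.} Take $t=1$. As $g>0.72$, we have $\theta_i\le0$ whenever $x_i\ge1$. Since $x_i\ge\max\{b,\kappa_{i-1}\}$, it follows that $\sum\theta_i-\beta\le\eta(b)$. Now \eqref{main} and Lemma 7(iv) give $C<T$.\eop

\hd{Proposition 3.} \emph{The case $D\le5.25$ does not arise.}

\hd{Proof.} Take $t=1$. Here $g>0.41$, so $\theta_1\le0$. If $x_2\le1$, then $\sum\theta_i-\beta\le\eta(\frac12)=0.35$. If $x_2>1$, then $x_3\ge\frac34$ and $x_4\ge\frac23$. Each of $\theta_2,\theta_3,\theta_4$ is then at most $0.1$, and the same bound holds. As $b<\frac12$, Lemma 7(i) gives $C\le m-0.18-\phi_{12}(D)$. But $\phi_{15}(D)-\phi_{12}(D)$ increases for $D\ge0$ and is less than $0.178$ at $D=5.25$. So $C<T$.\eop

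\section{Difficult Cases}
We are left with $x_4<1$, $b<\frac12$ and $D>5.25$. In particular $m\ge8$, by Lemma 3. We first show that $\Lambda^*$ has no short vectors, and use this to bound $D$.

\hd{Lemma 11.} \emph{If $1<R\le4$ and $1-1/R\ge15e^{-D/15}(R^{1/15}-1)$, then $B_m<1/R$.}

\hd{Proof.} Suppose $B_m\ge1/R$. Let $M$ be a sublattice of $\Lambda_{m-1}$ of least determinant, and put $u=D-D(M)$. Then $0\le u\le\log R$, and $M$ is a primitive W-lattice with $D(M)>0$. Hence $C(M)<\operatorname{rank}M-\phi_{15}(D-u)$. The slopes $\sigma_i$ of $\Lambda/M$ are at most $1$ and have product $e^{-u}$, so $\sum(1-\sigma_i)\ge1-e^{-u}$. By Lemma 1 and \eqref{slope},
$$m-C>\phi_{15}(D-u)+1-e^{-u}.$$
The right side is concave in $u$, and it is at least $\phi_{15}(D)$ at $u=0$ and at $u=\log R$. This contradicts \eqref{T}.\eop

Since $D>5.25$, we may take $R=2$. Thus $j=m$, and $m\le14$ by Proposition 1.

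\hd{Proposition 4.} \emph{We have $m\ge9$ and $D\le D_m$, where
$$D_9=5.44,\quad D_{10}=6.784,\quad D_{11}=7.9,\quad D_{12}=8.8,\quad D_{13}=D_{14}=9.3.$$}

\hd{Proof.} Regard $T$ as a function of $D$. Apply Lemma 3 to $\Lambda$, and to the union of $\Lambda$ with its translate through a deepest hole. This gives $D\le\Delta_m$ and
$$D+\log4+m\log\min\{1,T/4\}\le\Delta_m.$$
The left side is concave in $D$. At $D=\Delta_m-\log4$ we have $T>4$, so it equals $\Delta_m$ there. At $D=\Delta_m$ it exceeds $\Delta_m$, because $T>4^{1-1/m}$. Indeed, for $m=8,9,10,11$ this comparison reads
$$3.3641>3.3636,\quad3.52>3.43,\quad3.70>3.49,\quad3.90>3.53,$$
and for larger $m$ we have $T>4$. Therefore $D\le\Delta_m-\log4$ and $T>4$. This excludes $m=8$ and settles $m=9,10$.

For the other ranks let $E(D)=D+2\log(1+K)$, with $K$ as in Lemma 6 and $R$ fixed. The function $E$ is convex, because $\log K$ is convex and increasing in $T$, and $T$ is convex in $D$. In each row below, Lemma 11 applies with the stated $R$ on the whole interval, and the hypotheses of Lemma 6 hold. The values of $E$ and $E'$ are taken at the left end point.
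$$\begin{array}{c|c|c|c|c|c|c}
m&z_m&\text{interval}&R&E>&E'>&2\log V_m<\\\hline
11&9.355812&[7.9,\ 8.214]&2.9&10.05&0&10.026\\
12&9.936110&[8.8,\ 9.714]&3.3&11.68&0&11.578\\
13&10.512835&[9.3,\ 11.280]&3.6&13.49&-0.04&13.196\\
14&11.086370&[9.3,\ 10.3]&3.6&15.02&-0.13&14.876\\
14&11.086370&[10.3,\ 12.908]&4&15.81&-0.20&14.876
\end{array}$$
By convexity $E>2\log V_m$ on each interval, so Lemma 6 excludes it. The intervals cover $[D_m,\Delta_m-\log4]$.\eop

We now take $t=\min\{x_3,1\}$ in Lemma 10, and put $y=\min\{x_2,1\}$. Then $r<\frac34$, $\tau<2.14$, $g>0.41$, and
\begin{equation}\label{pent}
\tfrac23\le t\le y\le1,\qquad y\ge\tfrac34,\qquad t\ge\tfrac34y.
\end{equation}
We claim that
$$\sum\theta_i\le0.2(1-t)+0.4(y-t)+0.05t-tg\log(y/t^2).$$
Suppose first that $x_3\le1$. Then $\theta_3=0$ and $\theta_4\le0.05t$. As $x_1\le\frac32t$ and $g>0.3$, lowering $x_1$ to $\max\{1,x_2\}$ does not decrease $\theta_1$. If $x_2>1$, then lowering $x_1=x_2$ together to $1$ does not decrease $\theta_1+\theta_2$, because $x_2\le\frac43t$ and $g>0.4$. This gives the claim. If instead $x_3>1$, then $t=y=1$ and $\theta_4\le0.05-0.15(x_3-1)$. The claim then follows from the first inequality of \eqref{vert} with $a_i=x_i$.

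So \eqref{main} becomes
\begin{equation}\label{last}
C\le\tfrac1{15}+\tfrac8{15}y+(m-0.55)t-tF(r,s),\qquad s=D+(m-2)\log t+\log y.
\end{equation}
Moreover $s\le(m-3)\tau$, since $e^{-D}=x_1\cdots x_m\ge yt\,b^{m-3}$.

\hd{Proposition 5.} \emph{The cases $m=9,10,11$ do not arise.}

\hd{Proof.} Put $k=m-3$. By \eqref{last} and Lemma 7(iii),
$$C\le\Phi:=\tfrac1{15}+\tfrac8{15}y+(0.45+\varepsilon_k)t+(k+2)\Big(\frac{e^{-D}}{yt}\Big)^{1/k}.$$
This is convex in $(\log y,\log t)$, so it is largest at a vertex of the region \eqref{pent}. At $D=D_m$ we have the following upper bounds for $\Phi$ at the five vertices $(y,t)$, and lower bounds for $T$:
$$\begin{array}{c|ccccc|c}
m&(\frac34,\frac23)&(\frac89,\frac23)&(\frac34,\frac34)&(1,\frac34)&(1,1)&T\\[1mm]\hline
9&4.394&4.367&4.361&4.328&4.281&4.437\\
10&4.537&4.521&4.512&4.496&4.465&4.542\\
11&4.849&4.838&4.830&4.822&4.806&4.858
\end{array}$$
So $T-\Phi\ge0.005$ at $D=D_m$. The derivative of $T-\Phi$ in $D$ is at most $(1+2/k)(2e^{-D})^{1/k}-e^{-D/15}$. This is negative for $D\ge5.4$, and less than $0.003$ on $[5.25,5.4]$. Hence $\Phi<T$ on $[5.25,D_m]$, contrary to \eqref{T}.\eop

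\hd{Proposition 6.} \emph{The cases $m=12,13,14$ do not arise.}

\hd{Proof.} By \eqref{last}, Lemma 7(ii) and $y\le1$, we have $C\le\max\{\Phi_1,\Phi_2\}$, where
\begin{align*}
\Phi_1&=0.2+0.4y+(m-13.08)t+12\big(e^{-D}t^{14-m}/y\big)^{1/12},\\
\Phi_2&=0.2+0.4y+(m-1.017)t-0.87ts.
\end{align*}
Both decrease in $y$; for $\Phi_1$ this follows from $(e^{-D}t^{14-m})^{1/12}\ge(\frac49e^{-9.3})^{1/12}>0.43$. So we may put $y=t$.

Let $m=13$ or $14$. Then $\Phi_1$ increases in $t$ on $[\frac23,1]$, so
$$T-\Phi_1\ge15e^{-D/15}-12e^{-D/12}-2.52.$$
The right side decreases in $D$ and exceeds $0.02$ at $D=9.3$. For $m=12$ the difference $T-\Phi_1$ also decreases in $D$. At $D=8.8$ the AM-GM inequality gives
$$\Phi_1=0.2-0.68t+12(e^{-D}t)^{1/12}\le0.2+11(e^{-D}/0.68)^{1/11}<5.32<T.$$

Finally, \eqref{tan} with slope $0.87t$ gives $T\ge m-15+13.05t(1-\log(0.87t))-0.87tD$. Therefore
\begin{align*}
T-\Phi_2&\ge(m-15.2)(1-t)+0.284t+0.87(16-m)\,t\log(1/t)\\
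&\ge-3.2(1-t)+0.284t+3.48\,t\log(1/t),
\end{align*}
where we used $m\ge12$ and $t\log(1/t)\le1-t$. The last function is concave, and it exceeds $0.06$ at $t=\frac23$ and at $t=1$. So $C<T$ in every case.\eop

Propositions 1--6 show that there is no counterexample. This proves Theorem 2, and with it Theorem 1.

\section*{References}
\begin{enumerate}
\item B. J. Birch and H. P. F. Swinnerton-Dyer, \emph{On the inhomogeneous minimum of the product of $n$ linear forms}, Mathematika 3 (1956), 25--39.
\item H. F. Blichfeldt, \emph{The minimum values of positive quadratic forms in six, seven and eight variables}, Math. Z. 39 (1934), 1--15.
\item H. Chen and L. Xu, \emph{Counterexamples to the Woods conjecture in dimensions $d\ge24$}, J. Th\'eor. Nombres Bordeaux 31 (2019), 723--726.
\item H. Cohn and N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003), 689--714.
\item M. Dutour Sikiri\'c, \emph{The seven dimensional perfect Delaunay polytopes and Delaunay simplices}, arXiv:1505.03687.
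\item R. Erdahl, \emph{A cone of inhomogeneous second-order polynomials}, Discrete Comput. Geom. 8 (1992), 387--416.
\item D. R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984), 600--634.
\item R. J. Hans-Gill, M. Raka and R. Sehmi, \emph{On conjectures of Minkowski and Woods for $n=7$}, J. Number Theory 129 (2009), 1011--1033.
\item R. J. Hans-Gill, M. Raka and R. Sehmi, \emph{On conjectures of Minkowski and Woods for $n=8$}, Acta Arith. 147 (2011), 337--385.
\item L. Kathuria and M. Raka, \emph{On conjectures of Minkowski and Woods for $n=9$}, Proc. Indian Acad. Sci. (Math. Sci.) 126 (2016), 501--548; arXiv:1410.5743.
\item L. Kathuria and M. Raka, \emph{Refined estimates on conjectures of Woods and Minkowski}, arXiv:1501.03277.
\item L. Kathuria and M. Raka, \emph{On conjectures of Minkowski and Woods for $n=10$}, arXiv:2009.09992.
\item A. Korkine and G. Zolotareff, \emph{Sur les formes quadratiques}, Math. Ann. 6 (1873), 366--389.
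\item C. T. McMullen, \emph{Minkowski's conjecture, well-rounded lattices and topological dimension}, J. Amer. Math. Soc. 18 (2005), 711--734.
\item R. A. Pendavingh and S. H. M. van Zwam, \emph{New Korkin--Zolotarev inequalities}, SIAM J. Optim. 18 (2007), 364--378.
\item O. Regev, U. Shapira and B. Weiss, \emph{Counterexamples to a conjecture of Woods}, Duke Math. J. 166 (2017), 2443--2446.
\item U. Shapira and B. Weiss, \emph{Stable lattices and the diagonal group}, J. Eur. Math. Soc. 18 (2016), 1753--1767.
\item A. C. Woods, \emph{The densest double lattice packing of four spheres}, Mathematika 12 (1965), 138--142; \emph{Lattice coverings of five space by spheres}, ibid., 143--150; \emph{Covering six space with spheres}, J. Number Theory 4 (1972), 157--180.
\end{enumerate}

\end{document}
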